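\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\sD}{\mathsf D}
\newcommand{\sU}{\mathsf U}

\begin{document}
\title{Level repulsion in the localized phase}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study pairs of nearby eigenvalues of the Schr\"odinger operator with white noise potential on $[0,L]$. To leading order they are known to be independent. We prove that the two-point function at energies $E$ and $E+\nu$ equals $\rho(E)\rho(E+\nu)(L-\ell)_+^2+O(L)$, uniformly in $L$ and in small $\nu$. Here $\rho$ is the density of states, $\gamma$ is the Lyapunov exponent and $\ell=\gamma^{-1}\ln(1/\nu)$. This establishes the logarithmic level repulsion predicted for Anderson insulators, in dimension one. We also determine the correlation between the two eigenfunctions at all distances, and prove at every energy the law found by Gor'kov, Dorokhov and Prigara in 1983 for weak disorder. The proofs compare the explosions of two Riccati diffusions driven by the same noise. We show that one of them needs a time $\ell$, with Gaussian fluctuations, to gain an explosion on the other.
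\end{abstract}

\maketitle

\section{Introduction}

A basic fact about disordered quantum systems is that localization suppresses the repulsion between energy levels. Molchanov \cite{Mol} proved in 1981 that the rescaled eigenvalues of a one dimensional random Schr\"odinger operator converge to a Poisson process, and Minami \cite{Min} did the same for the Anderson model in the localized regime. The result has since been extended to the localization centers \cite{KN,GK}, to the white noise potential \cite{DL}, and recently to Bernoulli potentials \cite{Han} and band matrices \cite{FZ}.

The repulsion is not expected to disappear completely. Two states localized at distance $t$ are coupled by a tunnelling amplitude of order $e^{-\gamma t}$, where $\gamma$ is the Lyapunov exponent. Following Mott \cite{Mott}, one expects that their energies can be as close as $\nu$ only if $t$ exceeds
\begin{equation}\label{ell}
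\ell:=\frac1\gamma\,\ln\frac1\nu\,.
\end{equation}
In 1983, Gor'kov, Dorokhov and Prigara \cite{GDP} computed the correlation of the local densities of states at two close energies, for a weak white noise in dimension one, by a diagrammatic method. They found a peak at short distance, then a hole, and finally a return to independence through an error function centered at $\ell$. The hole produces a \emph{logarithmic repulsion} of the eigenvalues, discussed further in \cite{SI,AF}. The shape of the step was explained in \cite{ISOF} by a log-normal ansatz for the tunnelling amplitude. Heuristic computations at very negative energies can be found in \cite{KLP,FFG}.

To our knowledge, neither prediction has been proved for any random Schr\"odinger operator. The Poisson limit theorems do not detect them, because the relative correction in a box of length $L$ is of order $\ell/L$. Minami's inequality and its one dimensional variants \cite{Min,Klopp,DL} are upper bounds which independent levels satisfy as well, and the same is true of the separation of localization centers deduced from it in \cite{Nak}. Klein, Lenoble and M\"uller \cite[Section 2]{KLM} pointed out the lack of a convincing argument for Mott's assumption on the distance between resonating states.

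In this paper we prove both predictions for the white noise potential on the line, at every energy. Theorem \ref{th.levels} states that the two-point function of the eigenvalues in $[0,L]$ is
\[
\rho(E)\,\rho(E+\nu)\,(L-\ell)_+^2+O(L),
\]
where $\rho$ is the density of states. No relation between $L$ and $\nu$ is assumed. The factor $(L-\ell)_+^2$ is the area of the set of pairs of points of $[0,L]$ which are at distance at least $\ell$. Theorem \ref{th.profile} gives the correlation of the two eigenfunctions, uniformly in the distance. We do not address the analogous predictions in higher dimension.

Our starting point is the idea used by Allez and Dumaz \cite{AD} for the Tracy--Widom law at high temperature. Eigenvalues are counted by the explosions of a Riccati diffusion. A rare eigenvalue is then an escape from a trap, the escapes are almost independent because the diffusion starts afresh after each of them, and their rate is a stationary flux. The same authors applied this idea to the relative phase of the ${\rm Sine}_\beta$ process in \cite{AD2}. We apply it to two Riccati diffusions with energies $E$ and $E+\nu$ and the same noise. The trap is the diagonal, and an escape gives one extra explosion to the second diffusion. Poisson statistics correspond to instantaneous escapes. We show that the correction is given by the \emph{duration} of an escape, which we write as a sum of two independent exit times. We also use the matching of forward and backward solutions, which goes back to Halperin \cite{Hal} and to Goldsheid, Molchanov and Pastur \cite{GMP}, and which was developed for white noise in \cite{DL}.

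The paper is organized as follows. Section \ref{s.review} collects the facts we need about a single Riccati diffusion. Section \ref{s.trap} studies the escape of two coupled diffusions from the diagonal. The two theorems are stated and proved in Section \ref{s.results}, and applied to counting statistics in Section \ref{s.appl}. The more technical proofs are in two appendices.

\section{Hill's operator: A short review}\label{s.review}

Let $B$ be a standard Brownian motion. The operator
\[
\mathcal H_L:=-\frac{d^2}{dt^2}+B'(t)
\]
on $[0,L]$, with Dirichlet conditions, has simple eigenvalues $\lambda_1<\lambda_2<\cdots$ and real normalized eigenfunctions $\varphi_j$ \cite{FN}. Throughout the paper, the energy $E$ ranges over a fixed compact interval. Unless otherwise indicated, the positive constants $c,C,\kappa,\nu_0$ and those implicit in $O(\cdot)$ depend only on this interval.

A solution at energy $E$ satisfies $d\psi'=-E\psi\,dt+\psi\,dB$. Its Riccati transform $Y=\psi'/\psi$ solves
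\[
dY=-(E+Y^2)\,dt+dB .
\]
It explodes to $-\infty$ at each zero of $\psi$ and restarts from $+\infty$. When $Y(0)=+\infty$, the explosion times $\zeta_1<\zeta_2<\cdots$ form a renewal process, and the number of them in $(0,L]$ is the number of eigenvalues $\lambda_j\le E$. The explosion rate is therefore the integrated density of states. It is given by (see \cite{FL,Hal} and \cite[Section 3]{AD})
\[
N(E)=\Big(\sqrt{2\pi}\int_0^\infty v^{-1/2}e^{-2Ev-v^3/6}\,dv\Big)^{-1},\qquad \rho(E):=N'(E)>0 .
\]

To make the restart continuous, write $\psi=r\sin\theta$ and $\psi'=r\cos\theta$, with $r(0)=1$. Then $Y=\cot\theta$, and the phase $\theta\in\T:=\R/\pi\Z$ satisfies, in Stratonovich form,
\[
d\theta=(\cos^2\theta+E\sin^2\theta)\,dt-\sin^2\theta\circ dB,\qquad
d\ln r=\sin\theta\cos\theta\,\big((1-E)\,dt+\circ\,dB\big).
\]
We write $\P_\theta$ for the law started from $\theta$. The Lyapunov exponent $\gamma=\lim t^{-1}\E\ln r(t)$ equals $\rho/(4N)$ (see e.g.\ \cite[Section 2]{DL}). In particular it is smooth and positive. Differentiating the equation gives
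\begin{equation}\label{deriv}
\frac{\partial\theta(t)}{\partial\theta(0)}=r(t)^{-2},\qquad
\frac{\partial\theta(t)}{\partial E}=Z_t:=r(t)^{-2}\int_0^t\psi^2 .
\end{equation}
The pair $(\psi,\psi'-B\psi)$ solves a linear ordinary differential equation. Solutions are thus defined pathwise and depend continuously on $B$. With $A:=1+\sup_{[0,t]}|B|$, Gronwall's lemma applied to $(A\psi,\psi'-B\psi)$ gives
\begin{equation}\label{gron}
\sup_{s\le t}|\ln r(s)|\le C_tA,\qquad \int_0^t\psi^2\ge e^{-C_tA}.
\end{equation}

For a function $F$ of the phases, put $\check F(\theta):=F(-\theta)$. The stationary density $p$ of $\theta$ is given by \cite[Section 3.4]{AD}:
\[
p(\theta)\sin^2\theta=2N(E)\int_0^\infty e^{-2Ev-2y^2v+2yv^2-2v^3/3}\,dv,\qquad y=\cot\theta .
\]
It is positive and smooth in $(E,\theta)$. Near $\theta=0$ this is seen by substituting $v=u\tan^2\theta$.

We now recall time reversal. The function $\psi(t-\cdot)$ is a solution for the Brownian motion $B(t)-B(t-\cdot)$, and its phase is $-\theta(t-\cdot)$. Let $F\ge0$ be a functional of the solution on $[0,t]$, invariant under multiplication by scalars. The change of variable $\theta(0)\mapsto\theta(t)$ at fixed $B$ yields
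\begin{equation}\label{dual}
\int_\T \E_\theta\big[r(t)^{-2}F(\psi)\big]\,d\theta=\int_\T\E_\theta\big[F(\psi(t-\cdot))\big]\,d\theta .
\end{equation}
It follows that $r(t)^{-2}\check p(\theta(t))/\check p(\theta(0))$ is a martingale. Let $\widehat\P$ be the law with this density process. Under $\widehat\P$ we have $dB=d\widehat B+\omega(\theta)dt$, where $\widehat B$ is a Brownian motion and $\omega$ is smooth. By \eqref{dual}, the solution under $\widehat \P$ with initial density $\check p$ is the time reversal of the stationary solution under $\P$. It describes the decaying side of an eigenfunction.

The next two lemmas are standard. The second one is proved in Appendix \ref{a.aux}.

\begin{lemma}\label{l.drift}
Suppose that $dX=b\,dt+v\,dB$ up to a stopping time $\tau$, with $b\ge b_0>0$ and $|v|\le v_0$. Let $\kappa\le\min(1/2,b_0/v_0^2)$ and $c=\kappa b_0/2$. Then $e^{ct-\kappa X_t}$, stopped at $\tau$, is a supermartingale. The time spent in $[k,k+1]$ before $\tau$ has second moment at most $C\min(1,e^{-\kappa(X_0-k)})$, where $C$ depends only on $\kappa$ and $b_0$.
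\end{lemma}

\begin{proof}
The first claim is It\^o's formula. It implies that the interval is reached with probability at most $e^{-\kappa(X_0-k-1)}$. It also implies that, a time $t$ after the first visit, the process is alive and in the interval with conditional probability at most $e^{\kappa-ct}$.
\end{proof}

\begin{lemma}\label{l.one}
\begin{enumerate}
\item[(i)] For $t\ge1$, the density of $\theta(t)$ under $\P_\theta$ is uniformly within $Ce^{-ct}$ of $p$. The same holds for $\widehat\P_\theta$ and $\check p$.
\item[(ii)] There are functions $\chi,\hat\chi,\varsigma,\hat\varsigma\in C^\infty(\T)$, depending continuously on $E$, such that
\[
d(\ln r-\chi(\theta))=\gamma\,dt+\varsigma(\theta)\,dB,\qquad d(\ln r-\hat\chi(\theta))=-\gamma\,dt+\hat\varsigma(\theta)\,d\widehat B .
\]
Moreover $\sigma^2:=\lim t^{-1}{\rm Var}(\ln r(t))=\int\varsigma^2p=\int\hat\varsigma^2\check p>0$.
\item[(iii)] We have $\E_\theta[r(t)^{-\kappa}]\le Ce^{-ct}$. Two phases with the same energy and the same noise are at expected distance at most $Ce^{-ct}$ in $\T$ at time $t$.
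\end{enumerate}
\end{lemma}

\section{Escape of two coupled diffusions from the diagonal}\label{s.trap}

\subsection{Definition}
Let $0<\nu\le\nu_0$, with $\nu_0$ small, and define $\ell$ by \eqref{ell} with $\gamma=\gamma(E)$. The indices $1$ and $2$ refer to the energies $E$ and $E+\nu$. We consider two solutions $\psi_1,\psi_2$ driven by the same noise. We write $\theta=(\theta_1,\theta_2)\in\T^2$ and call $\alpha:=\theta_2-\theta_1$ the gap. The Wronskian satisfies
\begin{equation}\label{wron}
W:=\psi_1'\psi_2-\psi_1\psi_2'=r_1r_2\sin\alpha,\qquad W'=\nu\psi_1\psi_2,\qquad \Big|\frac{W'}W\Big|\le\frac\nu{|\sin\alpha|}.
\end{equation}
By \eqref{deriv}, the real lift of $\alpha$ crosses $\pi\Z$ only upwards. Up to a bounded error, $\alpha/\pi$ is the difference between the numbers of explosions of the two diffusions.

For $i=1,2$, let $\P^i$ be the law obtained by applying the change of measure $\widehat\P$ to the solution $\psi_i$, and let $B^i$ be the corresponding Brownian motion. Formula \eqref{dual} holds for pairs, with the Jacobian $(r_1r_2)^{-2}$. It shows that $\P^1$ and $\P^2$ have the invariant densities
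\[
\pi_1(\theta):=\check p_1(\theta_1)\,p_2(\theta_2),\qquad \pi_2:=\check\pi_1,
\]
and that the map $\theta(\cdot)\mapsto-\theta(t-\cdot)$ exchanges the two stationary processes.

We will use two corrected logarithms of the gap. Under $\P$, the process $S:=\ln|\sin\alpha|+\chi_1(\theta_1)+\chi_2(\theta_2)$ satisfies, off the diagonal,
\begin{equation}\label{S}
dS=\Big(\frac{W'}W-\gamma_1-\gamma_2\Big)dt-\big(\varsigma_1(\theta_1)+\varsigma_2(\theta_2)\big)dB .
\end{equation}
Under $\P^i$, the It\^o coefficients of $\ln r_j-\hat\chi_i(\theta_j)$ for $j=1$ and $j=2$ are close when $\alpha$ and $\nu$ are small. Hence, for $0<\alpha\le\pi/4$, the process $\widehat S:=\ln\sin\alpha+\hat\chi_i(\theta_1)+\hat\chi_i(\theta_2)$ satisfies
\begin{equation}\label{Shat}
d\widehat S=\Big(\frac{W'}W+2\gamma+O(\alpha+\nu)\Big)dt-\big(2\hat\varsigma_i(\theta_i)+O(\alpha)\big)dB^i .
\end{equation}
In this range $\sin\theta_1\sin\theta_2\ge-\sin^2\alpha$, so that
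\begin{equation}\label{almost}
W'/W\ge-\nu .
\end{equation}
We fix $\alpha_*\in(0,\pi/8]$ so small that the drift in \eqref{Shat} is at least $\gamma$ for $\alpha\le\alpha_*$ and small $\nu$. We set
\[
D:=\{0<\alpha<\alpha_*\},\qquad\Gamma:=\{\alpha=\alpha_*\},\qquad\tau:=\inf\{t:\theta(t)\in\Gamma\}.
\]
The diffusion can leave the strip $D$ only through the circle $\Gamma$.

\subsection{Exit time distribution}

\begin{proposition}\label{p.exit}
Let $\theta(0)\in D$ and $\Lambda:=1+|\ln(\alpha(0)/\nu)|$. For $i=1,2$,
\begin{gather}
\E^i[e^{c\tau}]\le C\alpha(0)^{-\kappa},\qquad \E^i[\alpha(t)^{-\kappa};\tau>t]\le C\alpha(0)^{-\kappa}e^{-ct},\label{exit1}\\
|\E^i[\tau]-\ell/2|\le C\Lambda,\qquad \E^i[(\tau-\ell/2)^2]\le C(\ell+\Lambda^2).\label{exit2}
\end{gather}
If $E$ is fixed, $\nu\to0$ and $\Lambda$ stays bounded, then $\gamma(\tau-\ell/2)/(\sigma\sqrt{\ell/2})$ converges in law to a standard Gaussian variable.
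\end{proposition}

\begin{proof}
Lemma \ref{l.drift} applied to $\widehat S$ gives \eqref{exit1}. Next, let $X$ be defined as $\widehat S$, with $\ln(\nu+\sin\alpha)$ in place of $\ln\sin\alpha$. Put $b:=\alpha+\nu/(\nu+\alpha)$. By It\^o's formula and \eqref{wron},
\[
dX=(2\gamma+O(b))\,dt-(2\hat\varsigma_i(\theta_i)+O(b))\,dB^i .
\]
When $\widehat S\in[k,k+1]$ we have $b\le Ce^k+C\min(1,\nu e^{-k})$. Summing the occupation bound of Lemma \ref{l.drift} over $k\le C$, we find that $\int_0^\tau b\,dt$ has $L^2$ norm at most $C\Lambda$. Since $X_\tau-X_0=\ln(1/\nu)+O(\Lambda)$, we obtain
\begin{equation}\label{exit3}
\big\|\gamma(\tau-\ell/2)-M_\tau\big\|_{L^2}\le C\Lambda,\qquad M_t:=\int_0^t\hat\varsigma_i(\theta_i)\,dB^i .
\end{equation}
Now $\E^i[M_\tau]=0$ and $\E^i[M_\tau^2]\le C\,\E^i[\tau]$, which gives \eqref{exit2}.

For bounded $\Lambda$, the difference $\tau-\ell/2$ is of order $\sqrt\ell$ in probability. By Doob's inequality, $M_\tau-M_{\ell/2}$ is then of order $\ell^{1/4}$. By Lemma \ref{l.one}, $\langle M\rangle_{\ell/2}/(\ell/2)\to\sigma^2$ in $L^2$. The martingale central limit theorem and \eqref{exit3} complete the proof.
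\end{proof}

\subsection{Transition probability density}

A single noise drives both phases, and the two equations coincide at $\nu=0$. The following estimate shows that the diffusion is nevertheless uniformly smoothing on the scale $\nu+|\sin\alpha|$. It is proved in Appendix \ref{a.aux}. We use the coordinates $(\vartheta,\alpha)$, with $\vartheta=\theta_1$.

\begin{lemma}\label{l.reg}
Let $\delta\in(0,1/2]$, $\alpha_0\in\T$, $a:=\nu+|\sin\alpha_0|$ and $U:=\{|\alpha-\alpha_0|<\delta a\}$. Let $(\mu_t)$ be a weakly continuous family of positive measures with $\mu_t(U)\le m$. Assume that it solves the Fokker--Planck equation of $\P$, $\P^1$ or $\P^2$ in $(t_0-\delta,t_0+\delta)\times U$. Then it has a smooth density there, and at $t=t_0$, $\alpha=\alpha_0$,
\[
\mu+|\partial_\vartheta\mu|+a|\partial_\alpha\mu|\le C_\delta\,m/a .
\]
\end{lemma}

We make two remarks on its use. First, if the starting point is outside $U$, we may extend the law by zero to negative times, and the bound then holds for all $t_0>0$. Second, the laws are weakly continuous in the starting point and in $(E,\nu)$, so the lemma makes the transition densities jointly continuous in these variables and the end point.

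Let $f_t$ be the density of $\theta(t)$ under $\P_0$, the law started from $(0,0)$. By Lemma \ref{l.one}(iii) and Lemma \ref{l.reg}, $f_t$ converges uniformly as $t\to\infty$ to a stationary density $f_\infty$.

\begin{proposition}\label{p.dens}
We have
\begin{align}
f_t&\le \frac{C\nu}{(\nu+|\sin\alpha|)^2}&&\text{on $\T^2$, for }1\le t\le\infty,\label{dens1}\\
f_t&\le \frac{C\nu}{\nu+|\sin\alpha|}&&\text{on $\T^2\setminus D$, for }0<t\le\infty.\label{dens2}
\end{align}
\end{proposition}

\begin{proof}
We may take $t$ finite. By \eqref{dual}, $(r_1r_2)^{-2}(s)\check f_{t-s}(\theta(s))$ is a martingale for $s<t$. Let $\tau_K$ be the hitting time of a closed set $K$, and let $\eps>0$. Optional stopping and \eqref{dual} show that
\[
\theta\mapsto\E_\theta\big[(r_1r_2)^{-2}(\tau_K)\check f_{t-\tau_K}(\theta(\tau_K));\ \tau_K\le t-\eps\big]
\]
is the density of $-\theta(t)$ under $\P_0$, on the event that $-\theta(\cdot)$ visits $K$ during $[\eps,t]$. Let $\eps\to0$. In any region which $-\theta(\cdot)$ cannot reach from the origin without visiting $K$ at a positive time, we obtain almost everywhere
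\begin{equation}\label{last}
\check f_t(\theta)=\E_\theta\big[(r_1r_2)^{-2}(\tau_K)\check f_{t-\tau_K}(\theta(\tau_K));\ \tau_K<t\big].
\end{equation}

Take first $K=\{|\sin\alpha|=M\nu\}$, with $M$ a large constant, and the region $\{|\sin\alpha|>M\nu\}$. Lemma \ref{l.reg} gives $f_s\le C/\nu$ on $K$ for all $s>0$. By \eqref{wron} and \eqref{last},
\[
\check f_t(\theta)\le\frac{CM^2\nu}{\sin^2\alpha}\ \E_\theta\Big[\exp\int_0^{\tau_K}\frac{2\nu\,ds}{|\sin\alpha(s)|}\Big].
\]
Before $\tau_K$, the drift in \eqref{S} is at most $-\gamma$. By Lemma \ref{l.drift} applied to $-S$, the last integral has mean at most $C/M\le1/2$, for every starting point in the region. Expanding the exponential and using the Markov property (Khas'minskii's lemma), we bound the expectation by $2$. Thus $f_t\le C\nu/\sin^2\alpha$ when $|\sin\alpha|\ge M\nu$, for all $t>0$. Together with Lemma \ref{l.reg}, this proves \eqref{dens1}. It also proves \eqref{dens2} for $\alpha\in[\alpha_*,\pi-\alpha_*]$.

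It remains to bound $\check f_t$ on $D$. Since the lifted gap is nonnegative under $\P_0$, formula \eqref{last} holds in $D$ with $K=\Gamma$. We have $(r_1r_2)^{-2}\le(r_1^{-2}+r_2^{-2})/W$, and therefore
\[
\check f_t(\theta)\le C\nu\sum_{i=1,2}\E^i_\theta\big[1/W(\tau)\big].
\]
Let $s=\tau\wedge1$ and $A=1+\sup_{[0,1]}|B|$. By \eqref{deriv}, \eqref{gron} and \eqref{almost},
\[
\alpha(s)\ge\nu e^{-CA},\qquad W(s)\ge(\nu+\alpha(0))e^{-CA},\qquad W(\tau)\ge W(s)e^{-\nu(\tau-s)} .
\]
By \eqref{exit1} and Jensen's inequality, the conditional mean of $e^{\nu(\tau-s)}$ at time $s$ is at most $(C\alpha(s)^{-\kappa})^{\nu/c}\le e^{CA}$. As $A$ has Gaussian tails under $\P^i$, we get $\E^i_\theta[1/W(\tau)]\le C/(\nu+\alpha(0))$. The bound extends to $\alpha=0$ by continuity.
\end{proof}

Inside the trap, equilibrium is reached at a rate which does not depend on $\nu$. The proof is in Appendix \ref{a.aux}.

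\begin{lemma}\label{l.conv}
For $t\ge1$, we have $\nu\sup_D|f_t-f_\infty|+\int_D|f_t-f_\infty|\le Ce^{-ct}$.
\end{lemma}

Let us describe the limit $\nu\to0$ at fixed $E$. By \eqref{deriv}, $\alpha(t)/\nu\to Z_t$ under $\P_0$. By Lemma \ref{l.reg}, $\nu f_t(\vartheta,\vartheta+\nu\xi)$ therefore converges locally uniformly to the density $F_t(\vartheta,\xi)$ of $(\theta_1(t),Z_t)$, for $1\le t<\infty$. Lemma \ref{l.conv} extends this to $t=\infty$, with $F_\infty:=\lim F_t$. The $F_t$ are uniformly Lipschitz and bounded by $C(1+\xi)^{-2}$. The probability density $F_\infty$ is invariant for the Markov process $(\theta_1(t),Z(t))$, where
\[
Z(t):=Z(0)\,r_1(t)^{-2}+Z_t .
\]
For $\xi>0$, set
\[
h_t(\vartheta,\xi):=\int_0^\infty\frac{F_t(\vartheta,z)}{\xi+z}\,dz .
\]
On the other side of the diagonal, the stationary density is smaller by a factor $\nu$. It comes from the paths which are completing an escape, and it is determined by their flux.

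\begin{proposition}\label{p.flux}
Fix $E$. As $\nu\to0$, locally uniformly in $(\vartheta,\xi)\in\T\times(0,\infty)$,
\[
f_\infty(\vartheta,\vartheta-\nu\xi)\longrightarrow\frac{\rho}{2\gamma}\,h_\infty(\vartheta,\xi).
\]
\end{proposition}

This is proved in Appendix \ref{a.flux}. It is needed only for the short distance term of Theorem \ref{th.profile}.

\subsection{Duration of an escape}

Let $k^i_t$ be the transition density of $\P^i$. By time reversal, we may define
\begin{equation}\label{K}
K_t(\theta,\eta):=\frac{k^1_t(\theta,-\eta)}{\pi_2(\eta)}=\frac{k^2_t(\eta,-\theta)}{\pi_1(\theta)},\qquad\theta,\eta\in\T^2 .
\end{equation}
For $\theta,\eta\in D$, this kernel counts the paths which start just above the diagonal and end just below it. Such a path has to go around the torus.

\begin{proposition}\label{p.K}
\begin{enumerate}
\item[(i)] If $\theta\in\Gamma$ and $|\alpha(\eta)|\le\alpha_*/2$, then $K_t(\theta,\eta)+K_t(\eta,\theta)\le C$ for all $t>0$.
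\item[(ii)] On $\Gamma\times\Gamma$, we have $|K_t-1|\le Ce^{-ct}$ for all $t>0$. On $\T^2\times\T^2$, we have $|K_t-1|\le C\nu^{-2}e^{-ct}$ for $t\ge1$.
\item[(iii)] Let $\theta(\cdot)$ and $\eta(\cdot)$ be independent, with laws $\P^1_\theta$ and $\P^2_\eta$ and exit times $\tau_1$ and $\tau_2$. For almost all $(\theta,\eta)\in D\times D$,
\begin{equation}\label{dead}
K_t(\theta,\eta)=\E\big[K_{t-\tau_1-\tau_2}\big(\theta(\tau_1),\eta(\tau_2)\big);\ \tau_1+\tau_2<t\big]\le C.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $\alpha(\eta)$ is at distance at least $\alpha_*/2$ from $-\alpha_*$. By Lemma \ref{l.reg} and extension by zero, $k^i_t(\eta,\cdot)\le C$ in a fixed neighborhood of $-\Gamma$, for all $t>0$. This proves (i), and shows that $K_t\le C$ on $\Gamma\times\Gamma$.

For (ii), consider the stationary process under $\P^1$ on $[0,t]$. The change of variable $\theta_1(0)\mapsto\theta_1(t)$ shows that $\theta_2(0)$, $\theta_1(t)$ and $B$ are independent, and that $B$ is a Brownian motion. Replace $\theta_1(0)$ and $\theta_2(t)$ by the phases, at the same times, of the solutions which vanish at $t/2$. By Lemma \ref{l.one}(iii), the errors have mean at most $Ce^{-ct}$. After this replacement, the pairs at times $0$ and $t$ are independent. Hence, for smooth $F$ and $G$,
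\[
\Big|\iint F(\theta)\,G(\eta)\,(K_t(\theta,\eta)-1)\,d\theta\,d\eta\Big|\le C\|F\|_{C^1}\|G\|_{C^1}e^{-ct}.
\]
For $t\ge1$, Lemma \ref{l.reg} and the two expressions in \eqref{K} show that $K_t$ is Lipschitz. The constant is $C\nu^{-2}$ everywhere, and $C$ in a fixed neighborhood of $\Gamma\times\Gamma$. Taking for $F$ and $G$ mollifiers of radius $e^{-ct/7}$ gives (ii), with a smaller $c$.

For (iii), a path from $D$ to $-D$ must hit $\Gamma$. The strong Markov property under $\P^1$ gives $K_t(\theta,\eta)=\E^1_\theta[K_{t-\tau}(\theta(\tau),\eta);\tau<t]$ for almost all $\eta\in D$. Similarly, for $\eta\in D$ we have $k^2_s(\eta,\cdot)=\E^2_\eta[k^2_{s-\tau}(\eta(\tau),\cdot);\tau<s]$ almost everywhere near $-\Gamma$. Both sides are continuous there, by the first paragraph, so this identity holds on $-\Gamma$. Substituting it in the previous one gives \eqref{dead}.
\end{proof}

\section{Statistics of two levels when $\nu\to0$}\label{s.results}

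\subsection{Eigenvalues and eigenfunctions}

Let $\rho^{(1)}_L$ and $\rho^{(2)}_L$ be the densities of the measures $\E\sum_j\delta_{\lambda_j}$ and $\E\sum_{j\ne k}\delta_{(\lambda_j,\lambda_k)}$. We will see that $\rho_L^{(1)}(E)=\rho(E)L+O(1)$. All the densities of this section exist and are continuous in the energies for $0<\nu\le\nu_0$, and we always use the continuous versions.

\begin{theorem}\label{th.levels}
For every compact interval of energies, there are $C,\nu_0>0$ such that for all $E$ in this interval, all $0<\nu\le\nu_0$ and all $L\ge2$,
\[
\Big|\rho^{(2)}_L(E,E+\nu)-\rho(E)\,\rho(E+\nu)\Big(L-\frac1{\gamma(E)}\ln\frac1\nu\Big)_+^2\Big|\le CL .
\]
\end{theorem}

The error has the size of a bounded shift of $\ell$. For $L\ge\ell^2$, the theorem gives the logarithmic repulsion in its usual form:
\[
\frac1L\Big(\rho^{(2)}_L(E,E+\nu)-\rho_L^{(1)}(E)\rho_L^{(1)}(E+\nu)\Big)=-\frac{2\rho(E)^2}{\gamma(E)}\,\ln\frac1\nu+O(1).
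\]

To describe the eigenfunctions, let $R_L(x,y)$ and $I_L(x,y)$ be the densities, at $(E,E+\nu)$ and at $E$ respectively, of
\[
\E\sum_{j\ne k}\varphi_j(x)^2\varphi_k(y)^2\,\delta_{(\lambda_j,\lambda_k)}\qquad\text{and}\qquad \E\sum_j\varphi_j(x)^2\varphi_j(y)^2\,\delta_{\lambda_j}.
\]
Let $\Phi$ be the standard Gaussian distribution function.

\begin{theorem}\label{th.profile}
Fix $E\in\R$. For $t>0$, the limits $R_\nu(t)$ of $R_L(x,x+t)$ and $I(t)$ of $I_L(x,x+t)$ exist as $x\to\infty$ and $L-x\to\infty$. We have $I(t)\le Ce^{-ct}$ and
\[
\lim_{\nu\to0}\ \sup_{t>0}\ \Big|R_\nu(t)-\frac\rho\gamma\,I(t)-\rho^2\,\Phi\Big(\frac{\gamma\,(t-\ell)}{\sigma\sqrt\ell}\Big)\Big|=0 .
\]
\end{theorem}

This is the picture of \cite{GDP}. At bounded distances, two \emph{different} eigenfunctions have the same correlation as a single one, up to the factor $\rho/\gamma=4N(E)$. At larger distances the correlation vanishes, until it rises to its independent value $\rho^2$ in a window of width $\sigma\sqrt\ell/\gamma$ around $\ell$.

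\subsection{Correlations and coupled diffusions}

Let $n_L(x)$ be the density at $E$ of $\E\sum_j\varphi_j(x)^2\delta_{\lambda_j}$, and let $q_t$ be the density of $\theta_1(t)$ under $\P_0$. The following formulas, of the type used in \cite{Hal,GMP,DL}, are proved in Appendix \ref{a.aux}.

\begin{lemma}\label{l.rice}
Let $0<x<y<L$ and $V:=\psi_1(x)^2/r_1(y)^2$. Then
\begin{align}
n_L(x)&=\E_0\big[\sin^2\theta_1(x)\,\check q_{L-x}(\theta_1(x))\big],\notag\\
R_L(x,y)&=\E_0\big[V\sin^2\theta_2(y)\,\check f_{L-y}(\theta(y))\big],\label{rice}\\
I_L(x,y)&=\E_0\big[V\sin^2\theta_1(y)\,h_{L-y}(-\theta_1(y),Z_y)\big]\qquad(y\le L-1).\notag
\end{align}
\end{lemma}

By reflection, $n_L(x)=n_L(L-x)$ and $R_L(x,y)=R_L(L-x,L-y)$. For $L\ge2$, Lemma \ref{l.one}(i) gives $n_L(x)=\int p\check p\sin^2+O(e^{-cx}+e^{-c(L-x)})$. Integrating over $x$ and comparing with the explosion rate, we recover Halperin's formula
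\begin{equation}\label{dos}
\rho(E)=\int_\T p\,\check p\,\sin^2,\qquad\text{and}\qquad\rho^{(1)}_L(E)=\rho(E)L+O(1).
\end{equation}

For $0<s\le\infty$, introduce the densities
\[
m_i^s(\theta):=\sin^2\theta_i\ \check p_i(\theta_i)\,f_s(\theta).
\]
By \eqref{dos}, the mass of $m_i^s$ is $\rho_i+O(e^{-cs})$. The factor $r_1(x)^2/r_1(y)^2$ in \eqref{rice} turns $\P$ into $\P^1$ on $[x,y]$, so that
\begin{equation}\label{pairing}
R_L(x,y)=\langle m_1^x,m_2^{L-y}\rangle_{y-x},\qquad \langle m,m'\rangle_t:=\iint m(\theta)K_t(\theta,\eta)m'(\eta)\,d\theta\,d\eta .
\end{equation}
We split each density as $m=m^++m^-$, with $m^+:=m1_D$. By \eqref{dens2}, $m_i^{s,-}$ is bounded by $C$ and has mass $O(\nu\ell)$.

Let $T:=\tau_1+\tau_2$, where the $\tau_i$ are independent and $\tau_i$ is the exit time under $\P^i$ with initial density proportional to $m_i^{\infty,+}$. By \eqref{dens1}, the variable $\Lambda$ of Proposition \ref{p.exit} has a bounded second moment under these initial laws. Therefore
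\begin{equation}\label{T}
\E[T]=\ell+O(1),\qquad\E[(T-\ell)^2]\le C\ell,\qquad \frac{\gamma(T-\ell)}{\sigma\sqrt\ell}\ \Longrightarrow\ \mathcal N(0,1),
\end{equation}
the convergence being for $\nu\to0$ at fixed $E$. Put $e(t):=\E[e^{-c(t-T)};T<t]$, so that $\int e\le C$.

\begin{lemma}\label{l.terms}
We have $R_L(x,y)\le C$ for all $0<x<y<L$. For $s,s'\in[1,\infty]$ and $t>0$,
\begin{align}
\langle m_1^{s,+},m_2^{s',+}\rangle_t&=\rho_1\rho_2\,\P[T<t]+O\big(e(t)+e^{-cs}+e^{-cs'}+\nu\ell\big),\label{pp}\\
\langle m_1^{s,+},m_2^{s',-}\rangle_t+\langle m_1^{s,-},m_2^{s',+}\rangle_t&=O(e^{-ct}+\nu\ell),\label{pm}\\
\langle m_1^{s,-},m_2^{s',-}\rangle_t&=O(\nu\ell).\label{mm}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{K}, $\langle m,m'\rangle_t\le C\|m\|_1\|m'\|_\infty$, and the same holds with the norms exchanged. This proves \eqref{mm} and bounds all the terms containing an $m^-$, for any $s,s'>0$. The remaining term is bounded by \eqref{dead}. Thus $R_L\le C$.

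In \eqref{pp}, Lemma \ref{l.conv} and \eqref{dead} allow us to replace $s$ and $s'$ by $\infty$. The claim then follows from \eqref{dead} and the bound on $\Gamma\times\Gamma$ in Proposition \ref{p.K}(ii).

The first term of \eqref{pm} is the integral of $\E^1_\theta[G(\theta(t))]$ against $m_1^{s,+}$, where
\[
G:=\frac{\check m_2^{s',-}}{\pi_1}\le\frac{C\nu}{\nu+|\sin\alpha|}.
\]
On $\{\tau>t\}$ we use $G\le C(\nu/\alpha)^\kappa$. By \eqref{exit1} and \eqref{dens1}, this event contributes $O(e^{-ct})$. On $\{\tau\le t\}$ we apply the Markov property at $\tau$. The part of $G$ carried by $\{|\alpha|\le\alpha_*/2\}$ contributes $O(\nu\ell)$, by Proposition \ref{p.K}(i). The rest of $G$ is $O(\nu)$ pointwise. The second term of \eqref{pm} is treated in the same way under $\P^2$.
\end{proof}

\subsection{Proof of Theorem \ref{th.levels}}

Since the eigenfunctions are normalized,
\[
\rho_L^{(2)}(E,E+\nu)=2\iint_{0<x<y<L}R_L(x,y)\,dx\,dy .
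\]
We claim that $R_L(x,y)$ may be replaced by $\rho_1\rho_2\P[T<t]$, with $t=y-x$, at a total cost $O(L)$. Both functions are bounded, so we may discard the layers $x<1$ and $y>L-1$. Choose a constant $C_1\ge2$ such that $\nu^{-2}e^{-cC_1\ell}\le1$.

For $t\le C_1\ell$, Lemma \ref{l.terms} bounds the difference by a constant times
\[
e(t)+e^{-ct}+e^{-cx}+e^{-c(L-y)}+\nu\ell .
\]
Each of the first four terms has integral $O(L)$. The last one contributes $O(L\nu\ell^2)=O(L)$.

For $t>C_1\ell$, formula \eqref{pairing} and Proposition \ref{p.K}(ii) bound the difference by a constant times
\[
\nu^{-2}e^{-ct}+e^{-cx}+e^{-c(L-y)}+\P[T\ge t].
\]
The integral is again $O(L)$, since $\int_{2\ell}^\infty\P[T\ge t]\,dt\le\E[(T-\ell)^2]/\ell\le C$. This proves the claim, and therefore
\[
\rho_L^{(2)}(E,E+\nu)=\rho_1\rho_2\,\E\big[(L-T)_+^2\big]+O(L).
\]
By Taylor's formula and \eqref{T},
\[
\big|\E[(L-T)_+^2]-(L-\ell)_+^2\big|\le2L\,|\E[T]-\ell|+\E[(T-\ell)^2]\le C(L+\ell).
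\]
This suffices if $L\ge\ell/2$. If $L<\ell/2$, the left side is at most $L^2\P[T<\ell/2]\le CL^2/\ell\le CL$.
\qed

\subsection{Proof of Theorem \ref{th.profile}}

Since $f_s\to f_\infty$ uniformly, \eqref{pairing} gives $R_\nu(t)=\langle m_1^\infty,m_2^\infty\rangle_t$. We can also pass to the limit in the formula for $I_L$. Indeed $\xi h_s(\vartheta,\xi)$ is bounded and converges uniformly, while $V$ and $1/Z_y$ have bounded moments by \eqref{gron}. With $(\theta_1(0),Z(0))$ distributed according to $F_\infty$, we get
\begin{equation}\label{I}
I(t)=\E\big[\sin^2\theta_1(0)\,r_1(t)^{-2}\sin^2\theta_1(t)\,h_\infty(-\theta_1(t),Z(t))\big].
\end{equation}
The function $h_\infty$ is bounded, by Proposition \ref{p.flux} and \eqref{dens2}. Hence $I$ is continuous on $[0,\infty)$.

We now let $\nu\to0$ in the four terms of $R_\nu$. By \eqref{T}, $\P[T<t]-\Phi(\gamma(t-\ell)/(\sigma\sqrt\ell))\to0$ uniformly in $t$. In particular, the probability that $T$ lies in an interval of given length tends to zero uniformly, so $\sup_te(t)\to0$. By \eqref{pp} and \eqref{mm}, the two terms with equal signs produce the Gaussian step.

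For the mixed terms, we return to the law $\P$, with initial density $f_\infty$:
\[
\langle m_1^{\infty,+},m_2^{\infty,-}\rangle_t=\E\big[1_D(\theta(0))\sin^2\theta_1(0)\,r_1(t)^{-2}\sin^2\theta_2(t)\,(f_\infty1_{D^c})(-\theta(t))\big].
\]
By \eqref{dens2}, the integrand is at most $Cr_1(t)^{-2}$. The pair $(\theta_1(0),\alpha(0)/\nu)$ converges in law to $F_\infty$. By \eqref{wron}, the process $(\theta_1,r_1,\alpha/\nu)$ then converges in law to $(\theta_1,r_1,Z)$, uniformly on compact time intervals, and $Z$ is positive. The point $-\theta(t)$ has gap $-\alpha(t)$, so Proposition \ref{p.flux} applies to it. Comparing with \eqref{I}, we find that this term converges to $\frac\rho{2\gamma}I(t)$, uniformly for bounded $t$. The other mixed term has the same limit, by the second expression in \eqref{K}.

Finally, \eqref{pm} shows that $I(t)\le Ce^{-ct}$ and that the convergence is uniform on $(0,\infty)$.
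\qed

\section{Applications to counting statistics}\label{s.appl}

Let $\mathcal N_L$ be the number of eigenvalues of $\mathcal H_L$ in $[E,E+\nu]$. For a Poisson variable, the second factorial moment is the square of the mean, and the variance equals the mean. Theorem \ref{th.levels} measures the defect in both identities.

\begin{corollary}
Let $n:=N(E+\nu)-N(E)$. Uniformly in $L\ge2$ and $0<\nu\le\nu_0$,
\[
\E[\mathcal N_L(\mathcal N_L-1)]=n^2(L-\ell)_+^2+O(\nu^2L).
\]
In particular, if $L\to\infty$, $\nu\to0$ and $L^{-1}\ln(1/\nu)\to u\in[0,\infty]$, then
\[
\frac{\E[\mathcal N_L(\mathcal N_L-1)]}{\E[\mathcal N_L]^2}\longrightarrow\Big(1-\frac u{\gamma}\Big)_+^2 .
\]
If $L\ge\ell^2$, then
\[
\frac{{\rm Var}(\mathcal N_L)}{\E[\mathcal N_L]}=1-8N(E)\,\nu\ln\frac1\nu+O(\nu).
\]
\end{corollary}

\begin{proof}
Integrate Theorem \ref{th.levels} over $[E,E+\nu]^2$. The diagonal carries no mass, because the eigenvalues are simple. For two energies of the window at distance $\nu'$, the length \eqref{ell} differs from $\ell$ by $O(1+\ln(\nu/\nu'))$, and this has a bounded average over the square. The first formula follows. The other two use in addition $\E[\mathcal N_L]=nL+O(\nu)$, which comes from \eqref{dos}, and $\rho/\gamma=4N$.
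\end{proof}

Thus the Poisson value of the second factorial moment is asymptotically correct exactly for the windows which are not exponentially small in $L$.

\appendix

\section{Proofs of auxiliary results}\label{a.aux}

We use H\"ormander's theorem \cite{Hor} and its uniform version \cite[Theorem B.1]{CHT}. Consider operators $\mathcal P=X^2+X'+g$ on an open subset of $\R^d$. Suppose that the vector fields $X,X'$ and the function $g$ depend continuously, in the $C^\infty$ topology, on a parameter in a compact set. Suppose also that $X$, $X'$ and their brackets up to a fixed length span $\R^d$ at every point, for every value of the parameter. Then $\mathcal P$ is hypoelliptic. Moreover, there is $\eps>0$ such that
\[
\|\phi u\|_{H^{s+\eps}}\le C\big(\|\phi_1\mathcal Pu\|_{H^s}+\|\phi_1u\|_{H^s}\big)
\]
for all real $s$, all cutoffs with $\phi_1=1$ near the support of $\phi$, and all smooth $u$. The constant does not depend on $u$ or on the parameter. By iteration, the interior $C^k$ norms of a measure which solves $\mathcal Pu=0$ are bounded by a uniform constant times its mass.

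\begin{proof}[Proof of Lemma \ref{l.reg}]
Identify functions on $\T$ with vector fields. The functions $v_1=\sin^2\theta$, $v_2=\cos^2\theta$ and $v_3=\sin2\theta$ span a Lie algebra $\mathfrak g$, with
\begin{equation}\label{sl2}
[v_2,v_1]=v_3,\qquad[v_1,v_3]=-2v_1,\qquad[v_2,v_3]=2v_2 .
\end{equation}
Take $|\alpha_0|\le\pi/2$, and set $\xi=\alpha/a$ and $\epsilon=\nu/a$. For $v\in\mathfrak g$, define
\begin{align*}
\sD v&:=v(\theta_1)\partial_{\theta_1}+v(\theta_2)\partial_{\theta_2}=v(\vartheta)\partial_\vartheta+\frac{v(\vartheta+a\xi)-v(\vartheta)}a\,\partial_\xi,\\
\sU v&:=\nu\,v(\theta_2)\partial_{\theta_2}=\epsilon\,v(\vartheta+a\xi)\,\partial_\xi .
\end{align*}
These fields extend smoothly to $a=0$, and the parameters $(E,a,\epsilon,\alpha_0/a)$ lie in a compact set. We have $[\sD v,\sD w]=\sD[v,w]$ and $[\sD v,\sU w]=\sU[v,w]$. Under $\P$, the noise field is $-\sD v_1$ and the drift is $X_0=\sD v_2+E\,\sD v_1+\sU v_1$. We compute
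\begin{gather*}
[X_0,\sD v_1]=\sD v_3,\qquad [X_0,\sD v_3]=2(\sD v_2-\sU v_1)-2E\,\sD v_1,\\
[X_0,\sD v_2-\sU v_1]=-2\sU v_3-E\,\sD v_3,\\
[\sD v_1,\sU v_3]=-2\sU v_1,\qquad[\sD v_2,\sU v_3]=2\sU v_2 .
\end{gather*}
So $\sD v_1$ and $\partial_t+X_0$ generate $\sD\mathfrak g$ and $\sU\mathfrak g$ in a bounded number of steps.

Now $\sD1=\partial_\vartheta$ and $\sU1=\epsilon\partial_\xi$. At a point $(\vartheta,\xi)$, the elements $\sin2(\cdot-\vartheta)$ and $1-\cos2(\cdot-\vartheta)$ of $\mathfrak g$ give, through $\sD$, the vectors $a^{-1}\sin(2a\xi)\partial_\xi$ and $a^{-1}(1-\cos2a\xi)\partial_\xi$. The Euclidean norm of these two coefficients is $2|\sin a\xi|/a$. On $U$ we have $\epsilon+|\sin a\xi|/a\ge1/2$. The bracket condition therefore holds in the variables $(t,\vartheta,\xi)$, including for the limiting values of the parameters.

Passing to the adjoint, or to $\P^i$, adds a smooth multiple of the noise field to the drift, and a term of order zero. This does not affect the bracket condition. The uniform estimate bounds the density in the variables $(\vartheta,\xi)$, and its derivatives, by $C_\delta m$. Returning to $\alpha$ gives the lemma.
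\end{proof}

\begin{proof}[Proof of Lemma \ref{l.one}]
By \eqref{sl2}, a single phase satisfies the bracket condition. Its transition density $q_t(\theta,\eta)$ is thus jointly continuous in $(E,\theta,\eta)$. The law of $\theta(1)$ has full support, since the noise can move $Y$ by any amount in a short time. Also, $q_1(\cdot,\eta)$ is not identically zero, because its integral against $p$ is $p(\eta)>0$. Hence $q_2\ge c$, and Doeblin's argument gives (i) for $\P$. By \eqref{dual}, the transition density of $\widehat\P$ is $q_t(-\eta,-\theta)\check p(\eta)/\check p(\theta)$, which gives (i) for $\widehat\P$.

The It\^o drift of $\ln r$ is a smooth function $b(\theta)$ with stationary mean $\gamma$. Set $\chi(\theta):=\int_0^\infty(\gamma-\E_\theta[b(\theta(t))])\,dt$. This function is continuous in $(E,\theta)$, and the generator maps it to $b-\gamma$. The uniform estimate gives its smoothness and the continuity in $E$ of its derivatives. We obtain (ii) with $\varsigma=\sin\theta\cos\theta+\chi'\sin^2\theta$. This does not vanish for small $\theta\neq0$, so $\sigma>0$. The same construction applies to $\widehat\P$. By time reversal, $\ln r(t)$ has under the stationary law $\widehat\P$ the distribution of $-\ln r(t)$ under the stationary law $\P$. This identifies the drift and the variance.

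The first bound in (iii) follows from (ii) and Lemma \ref{l.drift}. The Wronskian of two solutions at the same energy is constant, so $|\sin(\theta-\tilde\theta)|\le\min(1,1/(r\tilde r))\le(r\tilde r)^{-\kappa/2}$. The second bound follows by the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l.conv}]
By \eqref{dens1}, we may assume that $t$ is large. Drive the process started from the origin and a stationary copy, marked with tildes, by the same noise. In this proof, normalize the four vectors $(\psi_i,\psi_i')$ and $(\tilde\psi_i,\tilde\psi_i')$ to have norm $1$ at time $t$. Let $u=\eps t$. The following statements hold outside an event whose probability is exponentially small in $t$.
\begin{itemize}
\item For a suitable choice of signs, the two vectors with index $i$ are within $e^{-c_1t}$ at time $t$. This is Lemma \ref{l.one}(iii).
\item The transfer matrices from $t$ to the points of $[t-u,t]$ have norm at most $e^{C_1u}$. This follows from \eqref{gron} on unit intervals and Markov's inequality.
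\item For both copies, $(r_1r_2)(t-u)\le e^{-2c_2u}$ and $|\sin\alpha(t-u)|\le\nu e^{c_2u}$. This follows from Lemma \ref{l.one}(iii) and \eqref{dens1}.
\end{itemize}
The constants $c_1,c_2,C_1$ do not depend on $\eps$. By \eqref{wron},
\[
\sin\alpha(t)=W(t-u)+\nu\int_{t-u}^t\psi_1\psi_2 .
\]
Taking $\eps$ small, we get $|\sin\alpha(t)-\sin\tilde\alpha(t)|\le C\nu e^{-ct}$. The two angles are already exponentially close. So $|\alpha(t)-\tilde\alpha(t)|\le C\nu e^{-ct}$ as soon as one of them is within $2\alpha_*$ of $\pi\Z$.

In the variables $(\vartheta,\xi)=(\theta_1,\alpha/\nu)$, the two laws therefore differ by at most $C\|F\|_{C^1}e^{-ct}$ on test functions $F$ supported in $\{|\alpha|\le2\alpha_*\}$. In these variables the densities $\nu f_t$ and $\nu f_\infty$ are uniformly Lipschitz, by Lemma \ref{l.reg}. A mollifier of exponentially small radius gives the uniform bound. The integral bound follows, since both densities are at most $C(1+\xi)^{-2}$.
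\end{proof}

\begin{proof}[Proof of Lemma \ref{l.rice}]
Let $\theta^\lambda$ be the lifted phase at energy $\lambda$, started from $0$. Let $\tilde\theta^\lambda$ be the same phase for the noise reflected at $L$. Put $\Delta(\lambda):=\theta^\lambda(y)+\tilde\theta^\lambda(L-y)$. The two terms are independent, and the eigenvalues are the solutions of $\Delta\in\pi\Z$. By \eqref{deriv}, $\Delta'=Z_y+\tilde Z_{L-y}>0$. For $x\le y$, let $V^\lambda(x):=\psi^\lambda(x)^2/r^\lambda(y)^2$. At an eigenvalue, $\varphi_j(x)^2=V^{\lambda_j}(x)/\Delta'(\lambda_j)$. Hence, for a continuous compactly supported $F$ and an approximate identity $\delta_\eps$ on $\T$,
\begin{equation}\label{area}
\sum_jF(\lambda_j)\varphi_j(x)^2=\lim_{\eps\to0}\int F(\lambda)\,V^\lambda(x)\,\delta_\eps(\Delta(\lambda))\,d\lambda .
\end{equation}
By \eqref{gron}, $V^\lambda(x)/\Delta'\le e^{C_yA}$. So the integrals are bounded by $\|F\|_\infty e^{C_yA}(n+2)$, where $n$ is the number of eigenvalues below the top of the support of $F$. This bound has all its moments, because $n$ is a renewal count.

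Multiply two copies of \eqref{area}, at the points $x$ and $y$, with test functions of disjoint supports. Take expectations, integrating first over the noise on $[y,L]$. The product of the two approximate identities becomes a mollification of $f_{L-y}$ at the point $-\theta(y)$. Since $f_{L-y}$ is jointly continuous in the point and the energies, dominated convergence gives \eqref{rice}.

One copy of \eqref{area}, with $y=x$, gives $n_L$. For $I_L$, insert in \eqref{area} the additional factor $V^\lambda(y)/(Z_y+\tilde Z_{L-y})$. Integration over the noise on $[y,L]$ then produces $h_{L-y}$. The three expressions are continuous in the energies by dominated convergence.
\end{proof}

\section{Proof of Proposition \ref{p.flux}}\label{a.flux}

Let $Q_\nu(\vartheta,\xi):=f_\infty(\vartheta,\vartheta-\nu\xi)$ for $0<\nu\xi\le\pi/2$. By \eqref{dens2}, $Q_\nu\le C/(1+\xi)$. Fix $\xi_0>0$, and apply Lemma \ref{l.reg} at points with $\xi_0\le\xi\le\alpha_*/\nu$. We take $\delta$ so small that $U$ avoids the diagonal, so that $m=O(\nu)$. This gives $|\partial_\vartheta Q_\nu|+\xi|\partial_\xi Q_\nu|\le C_{\xi_0}/\xi$. It is therefore enough to identify an arbitrary locally uniform limit point $Q$. The function
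\[
g(\vartheta,u):=e^uQ(\vartheta,e^u)
\]
is bounded, and it is Lipschitz for $u\ge0$. In the limiting formulas below, $\theta$ and $r$ refer to a single solution at energy $E$, and $X_t:=2\ln r(t)$.

\medskip
\noindent\emph{Step 1: stationarity.} Let $\phi$ be continuous with compact support in $\T\times(0,\infty)$, extended by zero. We claim that for every $t>0$,
\begin{equation}\label{inv}
\iint\phi\,Q=\int_\T\E_\vartheta\Big[\int_\R g(\vartheta,u+X_t)\,\phi\big(\theta(t),e^u-Z_t\big)\,du\Big]d\vartheta .
\end{equation}
Apply the stationarity of $f_\infty$ to the function $\nu^{-1}\phi(\theta_1,-\alpha/\nu)$. If $\alpha(0)=-\nu\xi$ with $\xi$ fixed, then $-\alpha(t)/\nu\to\xi r(t)^{-2}-Z_t$ by \eqref{wron}. The substitution $\xi=e^{u+X_t}$ gives \eqref{inv}, provided that the other starting points are negligible.

By \eqref{wron} and \eqref{gron}, a path which ends in the support satisfies $|\sin\alpha|\le C_\phi\nu e^{C_tA}$ on $[0,t]$. For large $\xi$, this has probability $O(\xi^{-2})$. If $\alpha(0)\in[0,\pi/2]$, the path must pass through $\alpha=\pi/2$, so the probability is $O(\nu^2)$. Both contributions are negligible, and \eqref{inv} follows.

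\medskip
\noindent\emph{Step 2: the flux.} Let $k\in C_c^\infty(\R)$ have integral $1$. For small $\nu$ and $j\in\Z$, define a function of the lifted phases by
\[
G=j\quad\text{if }\alpha-j\pi\in[0,\tfrac\pi2],\qquad G=j+\int_{S-\ln\nu}^\infty k\quad\text{if }\alpha-j\pi\in(\tfrac\pi2,\pi).
\]
It is smooth, and $G-\alpha/\pi$ is bounded and periodic. The stationary mean of its drift is therefore the difference of the explosion rates, $N(E+\nu)-N(E)$. We compute this drift from \eqref{S}, divide by $\nu$ and pass to the limit. With $u':=u+2\chi(\vartheta)$, we get
\begin{equation}\label{flux}
\rho=\iint g(\vartheta,u)\Big[\big(2\gamma+O(e^{-u})\big)k(u')-2\varsigma(\vartheta)^2k'(u')\Big]d\vartheta\,du .
\end{equation}

\medskip
\noindent\emph{Step 3: renewal at the explosion times.} Let $g_\infty$ be a locally uniform limit of $g(\vartheta,u+u_n)$, where $u_n\to\infty$. Apply \eqref{inv} to $\phi(\vartheta,\ln\xi-u_n)$, with $\phi$ compactly supported in $\T\times\R$, and let $n\to\infty$. We find that $g_\infty\,d\vartheta\,du$ is invariant for the process $(\theta(t),u-X_t)$. By \eqref{dual}, the bounded continuous function $H(\vartheta,u):=g_\infty(-\vartheta,u)/\check p(\vartheta)$ satisfies
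\[
H(\vartheta,u)=\widehat\E_\vartheta\big[H(\theta(t),u-X_t)\big].
\]
The first explosion time $\zeta_1$ is finite under $\widehat\P$, because from any starting point an explosion occurs before time $1$ with probability bounded below. Optional stopping gives
\[
H(\vartheta,u)=\widehat\E_\vartheta\big[H(0,u-X_{\zeta_1})\big].
\]
For $\vartheta=0$, this is a convolution equation. By the Choquet--Deny theorem \cite{CD}, its bounded continuous solutions are invariant under translation by the points of the support of $X_{\zeta_1}$.

This support contains an interval. Indeed, take the smooth path $B$ for which the equation reads $\psi''=(\eps t-1)\psi$. Then $\psi'(\zeta_1)^2=1-\eps\int_0^{\zeta_1}\psi^2$, which is continuous and not constant for $\eps$ near $0$. Each such value is in the support, since $X_{\zeta_1}$ is continuous in $B$ near these paths and $\widehat\P$ is locally equivalent to $\P$.

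Thus $H$ is constant, and $g_\infty(\vartheta,u)=H\,p(\vartheta)$. Apply \eqref{flux} to $k(\cdot-u_n)$. Since $\int k'=0$, the limit is $\rho=2\gamma H$. We have proved that
\begin{equation}\label{ginf}
g(\vartheta,u)\longrightarrow\frac\rho{2\gamma}\,p(\vartheta)\qquad\text{uniformly in $\vartheta$, as }u\to\infty .
\end{equation}

\medskip
\noindent\emph{Step 4: conclusion.} Let $t\to\infty$ in \eqref{inv}. On the support of the integrand, $u$ is bounded below, and $X_t\to\infty$ in probability. Moreover
\[
\int\phi(\theta(t),e^u-Z_t)\,du=\int\frac{\phi(\theta(t),\xi)}{\xi+Z_t}\,d\xi,
\]
and the same integral for $|\phi|$ is bounded. So \eqref{ginf} allows us to replace $g$ by $\frac\rho{2\gamma}p$. When $\theta(0)$ has density $p$, the pair $(\theta(t),Z_t)$ converges in law to $F_\infty$, because it differs from the stationary pair $(\theta(t),Z(t))$ by $Z(0)r(t)^{-2}$. Hence $\iint\phi\,Q=\frac\rho{2\gamma}\iint\phi\,h_\infty$, which identifies $Q$.
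\qed

\end{document}
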